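\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Example}{Example}[section]
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\D{\mathbb D}\def\T{\mathbb T}\def\Ob{\mathbb O}\def\I{\mathbb I}
\def\A{\mathbb A}\def\M{\mathbb M}\def\bE{\mathbf E}
\def\Hc{\mathcal H}\def\Ec{\mathcal E}\def\Fc{\mathcal F}\def\Pc{\mathcal P}
\def\Wc{\mathcal W}\def\Oc{\mathcal O}\def\Rc{\mathcal R}\def\Qc{\mathcal Q}
\def\sP{\mathsf P}\def\hP{\widehat{\mathsf P}}\def\pl{\mathfrak p}
\def\d{\mathrm d}\def\x{\mathrm x}\def\eps{\varepsilon}\def\op{\mathrm{op}}
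\def\trans{^{\intercal}}

\title{A Parisi formula for the optimal control\\ of non exchangeable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A planner steers $N$ diffusions that interact through a graphon and, in the cost, through independent random couplings of size $N^{-1/2}$. At this size the mean-field approximation fails. We prove that the optimal cost still converges, and we compute the limit, which does not depend on the law of the couplings. It is the value of a mean-field control problem with one new term: a sum of Parisi ground state energies, one for each increment of the martingale that predicts an agent's contribution to the interaction. We assume no convexity of the running and terminal costs, no ellipticity and no smallness. The proof shows that successive decisions behave as if each of them faced a fresh copy of the couplings.
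\end{abstract}

\section{Introduction}

Mean-field control replaces the cooperative optimization of a large population by the control of one McKean--Vlasov equation. For exchangeable agents this is well understood: see \cite{Lac,DPT} for the convergence of the values and \cite{Mun} for the optimal rate. De Crescenzo, Fuhrman, Kharroubi and Pham \cite{DFKP} constructed the limit problem for heterogeneous agents, proved its dynamic programming principle and derived its Bellman equation. The link with finite networks is only formal in their paper. It has since been established in several settings \cite{CL,Dje,MP}. Without any graphon structure, Jackson and Lacker \cite{JL} proved for convex costs and pairwise weights $w_{ij}$ that the loss per agent from using distributed controls is $O(N^{-1}\sum_{i,j}w_{ij}^2)$.

These results concern networks with $\sum_{i,j}w_{ij}^2=o(N)$, in which individual links average out. The basic model of a network in which they do not is
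\begin{equation}\label{weights}
w_{ij}=\frac{G(u_i,u_j)}{N}+\frac{\Gamma_{ij}}{\sqrt{2N}},
\end{equation}
where $G$ is a graphon, $u_i$ is the label of agent $i$, and the $\Gamma_{ij}$ are independent with mean zero and variance one. Both terms contribute at order one to the cost per agent, and a planner who knows $\Gamma$ can exploit the second. Without noise, her problem already contains the ground state of the Sherrington--Kirkpatrick (SK) model, whose energy is given by the Parisi formula \cite{Gue,Tal,AC}. With noise, she must solve a succession of such problems, each created by her earlier decisions and by randomness that she could not foresee.

The uncontrolled dynamics at this scale was analysed in \cite{BG}. If the control is an unconstrained drift with quadratic cost and the noise is additive, the Cole--Hopf transform turns the value into a free energy with path-valued spins, a type of model treated in \cite{AB}. Urbani \cite{Urb} studied disordered control problems by the methods of statistical physics. For a general Hamiltonian the value is a nested sequence of minimizations and expectations, and is not a free energy. To our knowledge, even the existence of its limit was unknown.

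\paragraph{Our work and contributions.}
We solve this convergence problem when the disordered term is a reward
\[
\frac1N\sum_{i,j}\frac{\Gamma_{ij}}{\sqrt{2N}}\Big(\int_0^T\phi(X^i_t)\cdot\phi(X^j_t)\,\d t+\psi(X^i_T)\cdot\psi(X^j_T)\Big),
\]
while graphon interactions may enter both the dynamics and the cost. The planner observes the couplings and all the agents. Theorem \ref{main} states that her optimal cost converges to
\begin{equation}\label{intro}
v=\inf_{\pl}\Big\{J(\pl)-\sum_{k}\sP\big(m_k-m_{k-1}\,\big|\,h_{k-1},\eta_k\big)\Big\}.
\end{equation}
Here $\pl$ is a randomized control for \emph{one} agent, who at dates $t_k$ makes an observation $\eta_k$ and receives an instruction, and $h_k$ is her history. The term $J$ is the usual mean-field cost. The martingale $m_k$ is the conditional expectation of $(\phi(X_\cdot),\psi(X_T))$ given $h_k$, and $\sP$ is an explicit Parisi variational formula.

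The formula also describes nearly optimal policies. At each date the planner draws the instructions independently, as in mean-field control. She then permutes them among agents with identical histories so as to raise the spin glass energy.

The main difficulty is that the histories at date $t_k$ were chosen using $\Gamma$, so that static spin glass theory does not apply to the next decision. We show that this dependence has no effect in the limit. If the covariance matrix of the increments across agents has small Frobenius norm, their energy concentrates so strongly that a union bound over all past histories is affordable. We then show that any control can be analysed through such increments, and that such increments achieve the full static energy.

Several tools come from earlier work. Concentration through nearly orthogonal replicas is due to Subag \cite{Sub}; see also \cite{CPS}. Our Lemma \ref{conc} is a version of it for randomized responses. We adapt Chatterjee's proof of disorder chaos \cite{Cha}, and we use the pinning lemma of \cite{Mon,RT}. The static input is the Parisi formula for vector spins, due to Panchenko \cite{Pan}, in the form proved by H.-B. Chen \cite{Che}.

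The volatility is not controlled in this paper, and the disorder enters only the cost, through a positive semidefinite kernel. Indefinite kernels lead to non-convex spin glasses, whose static theory has advanced very recently \cite{Ho,CHI}. We do not treat them.

\paragraph{Outline.}
Section \ref{secPb} presents the two control problems and the main theorem. Section \ref{secStat} treats a single decision, and Section \ref{secDec} decouples a decision from the past. The theorem is proved in Section \ref{secConv}. Appendix \ref{appA} contains the discretization estimates and Appendix \ref{appB} two auxiliary results.

\paragraph{Notations.}
\begin{itemize}
\item Scalar products are written $x\cdot y$. The symbol $|\cdot|$ denotes a Hilbert norm, the Frobenius norm of a matrix, or a cardinality, and $\|\cdot\|_\op$ is the operator norm. Symmetric matrices carry the semidefinite order.
\item For $s=(s_i)_{i\le N}$ we set $\|s\|_N^2=\frac1N\sum_i|s_i|^2$ and $R(s,s')=\frac1N\sum_i s_i\otimes s_i'$.
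\item $\bE$ is the average over the couplings. $\E$ is the average over all other randomness, the couplings being fixed, and $\|\cdot\|_2$ is the associated $L^2$ norm. Relative entropy is denoted by $\mathrm{Ent}$.
\item Constants $C$ never depend on $N$, on $\Gamma$ or on the control. In Section \ref{secConv}, their dependence on discretization parameters is shown by subscripts.
\end{itemize}

\section{The disordered system and the limit control problem}\label{secPb}

\subsection{The problem with $N$ agents}

Let $A$ be a compact metric space. An admissible control is a progressively measurable $A^N$-valued process $\alpha$ on some filtered probability space with independent $\ell$-dimensional $(\Fc_t)$-Brownian motions $W^1,\dots,W^N$. The states in $\R^d$ solve
\begin{equation}\label{sde}
\d X^i_t=b(X^i_t,\alpha^i_t,\mu^N_t)\,\d t+\sigma(X^i_t,\mu^N_t)\,\d W^i_t,\qquad X_0^i=x_i^N,\qquad \mu^N_t=\frac1N\sum_j\delta_{X^j_t}.
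\end{equation}
Given $\phi,\psi:\R^d\to\R^{d'}$, we map a path $x$ to
\[
\Phi(x)=\big((\phi(x_t))_{t\le T},\psi(x_T)\big)\in\Hc:=L^2([0,T];\R^{d'})\times\R^{d'} .
\]
For a matrix $\Gamma$ and $s\in\Hc^N$, let
\[
H_N(s)=\frac1{\sqrt2\,N^{3/2}}\sum_{i,j=1}^N\Gamma_{ij}\,s_i\cdot s_j .
\]
The cost and the value are
\begin{align*}
J_N(\alpha)&=\frac1N\sum_i\E\Big[\int_0^Tf(X^i_t,\alpha^i_t,\mu^N_t)\,\d t+g(X^i_T,\mu^N_T)\Big]-\E\big[H_N\big((\Phi(X^i))_i\big)\big],\\
V_N&=V_N(\Gamma,x^N)=\inf_\alpha J_N(\alpha).
\end{align*}
The infimum is taken for each fixed $\Gamma$.

\begin{Assumption}\label{A1}
The functions $b,\sigma,f,g,\phi,\psi$ are bounded and Lipschitz in all their arguments, with the distance $\Wc_2$ on $\Pc_2(\R^d)$. The measures $\frac1N\sum_i\delta_{x_i^N}$ converge in $\Wc_2$ to some $\mu_0$.
\end{Assumption}

\begin{Assumption}\label{A2}
For each $N$, the $\Gamma_{ij}$ are independent with mean $0$ and variance $1$. Moreover $\bE\|\Gamma\|_\op=O(\sqrt N)$ and $\max_{i,j}\bE|\Gamma_{ij}|^3=o(\sqrt N)$.
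\end{Assumption}

\begin{Remark}
Since $\sigma$ may be degenerate, time and the label $u_i$ can be coordinates of the state. Thus $b,\sigma,f,g$ may contain heterogeneous coefficients and Lipschitz graphon interactions, such as the first term of \eqref{weights}, and $\phi,\psi$ may depend on the label. Assumption \ref{A2} holds for i.i.d.\ standardized entries with a fixed law having a finite fourth moment \cite{Lat}. It also holds for the standardized adjacency matrix of a directed Erd\H{o}s--R\'enyi graph with edge probability in $[\frac{\log N}N,\frac12]$ \cite{BvH}.
\end{Remark}

We set $B^2=T\sup|\phi|^2+\sup|\psi|^2$, so that $|\Phi|\le B$, and $K_N=1+N^{-1/2}\|\Gamma\|_\op$. We shall often use
\begin{equation}\label{lipH}
|H_N(s)-H_N(s')|\le\frac{\|\Gamma\|_\op}{\sqrt{2N}}\,\|s-s'\|_N\,\big(\|s\|_N+\|s'\|_N\big).
\end{equation}
Together with the usual stability estimate for \eqref{sde}, it gives
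\begin{equation}\label{lipV}
|V_N(\Gamma,x)-V_N(\Gamma,x')|\le CK_N\|x-x'\|_N .
\end{equation}

\subsection{The Parisi energy}

\begin{Definition}\label{defP}
Let $\theta$ and $\Delta$ be random variables with finite ranges $\Theta$ and $\D\subset\Hc$. Identify the span of $\D$ with $\R^D$ and set $Q=\E[\Delta\Delta\trans]$. Take as parameters an integer $r\ge0$, numbers $0<\beta_1<\dots<\beta_r<\beta$, matrices $0\le q_0\le\dots\le q_r$, and a function $\lambda:\Theta\times\D\to\R$. Let $\mathsf g_0,\dots,\mathsf g_r$ be independent centered Gaussian vectors, independent of $\theta$, with covariances $q_0,q_1-q_0,\dots,q_r-q_{r-1}$. Define
\[
U_r(\theta)=\frac1\beta\log\sum_{s\in\D}e^{\beta(s\cdot(\mathsf g_0+\dots+\mathsf g_r)+\lambda(\theta,s))},\qquad
U_{l-1}(\theta)=\frac1{\beta_l}\log\E_{\mathsf g_l}e^{\beta_lU_l(\theta)}.
\]
The \emph{Parisi energy} of $\Delta$ given $\theta$ is the following infimum over all the parameters:
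\begin{equation}\label{parisi}
\sP(\Delta|\theta)=\inf\Big\{\E\big[U_0(\theta)-\lambda(\theta,\Delta)\big]-\frac14\sum_{l=1}^r\beta_l\big(|q_l|^2-|q_{l-1}|^2\big)+\frac\beta4|Q-q_r|^2\Big\}.
\end{equation}
\end{Definition}

A \emph{history} is a finitely valued random vector $h=(\eta_0,\zeta_0,\dots,\eta_n,\zeta_n)$. We write $h_k=(\eta_0,\zeta_0,\dots,\eta_k,\zeta_k)$, with $h_{-1}$ trivial. For a bounded $\Hc$-valued random variable $\Psi$ on the same space, we set
\begin{equation}\label{defE}
\Ec(\Psi)=\sum_{k=0}^n\sP(m_k-m_{k-1}\,|\,h_{k-1},\eta_k),\qquad m_k=\E[\Psi|h_k],\quad m_{-1}=0 .
\end{equation}
We write $\Ec_\rho$ when the law $\rho$ of $h$ needs to be specified.

\subsection{The limit problem}

Let $X_0$ have law $\mu_0$ and let $W$ be an independent Brownian motion.

\begin{Definition}
A \emph{plan} $\pl$ consists of dates $0=t_0<\dots<t_n=T$ and, for each $k$:
\begin{itemize}
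\item[(i)] an \emph{observation} $\eta_k$, which is a finitely valued Borel function of $X_0$ if $k=0$, and of $(W_t-W_{t_{k-1}})_{t\in[t_{k-1},t_k]}$ if $k\ge1$;
\item[(ii)] a finitely valued \emph{instruction} $\zeta_k$, drawn from a kernel $\kappa_k(\cdot|h_{k-1},\eta_k)$ with new independent randomness;
\item[(iii)] if $k<n$, a Borel map $\mathrm a_k$ giving the control $\alpha_t=\mathrm a_k(t,\zeta_k)$ on $[t_k,t_{k+1})$.
\end{itemize}
\end{Definition}

A plan determines the solution of
\begin{equation}\label{mkv}
\d X_t=b(X_t,\alpha_t,\mu_t)\,\d t+\sigma(X_t,\mu_t)\,\d W_t,\qquad \mu_t=\P_{X_t},
\end{equation}
and the mean-field cost $J(\pl)=\E[\int_0^Tf(X_t,\alpha_t,\mu_t)\d t+g(X_T,\mu_T)]$. We define
\[
v=\inf_\pl\big\{J(\pl)-\Ec(\Phi(X))\big\},
\]
and we denote by $v_n$ the same infimum over plans with dates $t_k=kT/n$.

\begin{Theorem}\label{main}
Under Assumptions \ref{A1} and \ref{A2},
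\[
\lim_{N\to\infty}\bE\,|V_N-v|^2=0 .
\]
Moreover $0\le v_n-v\le Cn^{-1/2}$, where $C$ depends only on $T$ and on the coefficients.
\end{Theorem}

When $\phi=\psi=0$, the term $\Ec$ vanishes and we are left with a mean-field control problem of the kind studied in \cite{DFKP}, in label-state form. The next example shows that observing the other agents has a value of order one, carried by the terms $k\ge1$ of \eqref{defE}.

\begin{Example}
Let the state be $(t,y,x)$, started at the origin, with $\d y=\chi_1(t)\d W$, $\d x=\chi_2(t)\alpha_t\d t$ and $A=[-1,1]$. The Lipschitz functions $\chi_1,\chi_2\ge0$ have integral one and are supported in $[0,T/2]$ and $[T/2,T]$ respectively. Take $f=g=\phi=0$ and $\psi=\chi(y)x$ for $|x|\le1$, where $\chi$ is Lipschitz with values in $[0,1]$. Let $P_*=\lim\bE\max_{\{\pm1\}^N}H_N>0$ be the SK ground state energy.

Suppose that each agent knows $\Gamma$ but sees only her own noise. Then the $\Phi(X^i)$ are independent, with means bounded by $\bar\chi=\E\chi(y_T)$. Up to negligible diagonal terms, $H_N$ is affine in each coordinate, so the cost is at least $-\bar\chi^2P_*-o(1)$.

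Now consider the plan that observes at time $T/2$ whether $\chi(y)=1$, an event of probability $p$. It uses $\alpha=\pm1$ with equal probabilities on this event, and $\alpha=0$ otherwise. The SK ground state has magnetization $o(N)$ by symmetry, so Proposition \ref{static} below gives $\Ec=p^{3/2}P_*$, all of it from the term $k=1$. If $\chi$ is close to the indicator of $\{y>0\}$, then $p^{3/2}\approx2^{-3/2}$ exceeds $\bar\chi^2\approx 1/4$.
\end{Example}

\section{The static problem}\label{secStat}

From now until Section \ref{secUniv}, the $\Gamma_{ij}$ are standard Gaussian. Then $\bE\|\Gamma\|_\op\le2\sqrt N$, $\bE K_N^2\le C$, and
\begin{equation}\label{cov}
\bE\big[H_N(s)H_N(s')\big]=\frac1{2N}|R(s,s')|^2 .
\end{equation}
We recall the interpolation formula. If $\mathsf X_\gamma$ is a centered Gaussian process on a finite set, with covariance $c_\gamma$ affine in $\gamma$, and $u$ is deterministic, then
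\begin{equation}\label{interp}
\frac{\d}{\d\gamma}\bE\log\sum_se^{\mathsf X_\gamma(s)+u(s)}=\frac12\,\bE\big\langle\dot c(s^1,s^1)-\dot c(s^1,s^2)\big\rangle ,
\end{equation}
where $s^1,s^2$ are independent samples from the Gibbs measure $\langle\cdot\rangle$.

Fix finite sets $\Theta$ and $\D\subset\Hc$. For $\theta\in\Theta^N$, let $\mathfrak S(\theta)$ be the group of permutations $\pi$ of $\{1,\dots,N\}$ with $\theta\circ\pi=\theta$. For $s\in\D^N$, set
\[
\mathsf M_N(\theta,s)=\max_{\pi\in\mathfrak S(\theta)}H_N(s\circ\pi),
\]
and let $\hP(s|\theta)$ be the Parisi energy of the empirical law of $(\theta_i,s_i)_{i\le N}$.

\begin{Proposition}\label{static}
\begin{itemize}
\item[(i)] $\sP(\Delta|\theta)$ is a continuous nonnegative function of the law of $(\theta,\Delta)$ on $\Theta\times\D$, and
\[
\epsilon_N:=\max_{\theta,s}\big|\bE\,\mathsf M_N(\theta,s)-\hP(s|\theta)\big|\longrightarrow0 .
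\]
\item[(ii)] For finitely valued $\theta,\Delta,\Delta'$,
\[
|\sP(\Delta|\theta)-\sP(\Delta'|\theta)|\le\sqrt2\,\|\Delta-\Delta'\|_2\,(\|\Delta\|_2+\|\Delta'\|_2).
\]
\item[(iii)] Let $\mathsf Z(\theta)=\max_{s\in\D^N}(H_N(s)-\hP(s|\theta))^+$. Then $\max_\theta\log\bE\exp(N^{3/4}\mathsf Z(\theta))=o(N^{3/4})$.
\end{itemize}
\end{Proposition}

\begin{proof}
(i) Fix $\beta>0$. Given counts $\mathbf n\in\mathbb N^{\Theta\times\D}$ with sum $N$, choose $\theta$ with the corresponding numbers of each type. Let $\Oc(\mathbf n)$ be the set of $s$ such that $(\theta,s)$ has counts $\mathbf n$. It is an orbit of $\mathfrak S(\theta)$, and $R(s,s)$ takes a constant value $Q_{\mathbf n}$ on it. Set
\[
\mathsf s(\mathbf n)=\frac1\beta\,\bE\log\sum_{s\in\Oc(\mathbf n)}e^{\beta NH_N(s)}-\frac\beta4N|Q_{\mathbf n}|^2 ,
\]
which does not depend on the choice of $\theta$ and satisfies $|\mathsf s(\mathbf n)|\le CN$.

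Let $\mathbf n'$ have sum $N'$. We have $\Oc(\mathbf n)\times\Oc(\mathbf n')\subset\Oc(\mathbf n+\mathbf n')$. Following \cite{GT}, interpolate on this product from two independent systems to the joint one. By \eqref{cov} and the convexity of $|\cdot|^2$, we have $\dot c\le0$. The diagonal term in \eqref{interp} is compensated exactly by the correction in $\mathsf s$. Hence $\mathsf s(\mathbf n+\mathbf n')\ge\mathsf s(\mathbf n)+\mathsf s(\mathbf n')$.

Suppose $N'\le N$. At most $N'$ transpositions bring any element of $\Oc(\mathbf n+\mathbf n')$ into $\Oc(\mathbf n)\times\Oc(\mathbf n')$. Deleting the last $N'$ sites then defines a map into $\Oc(\mathbf n)$ with fibres of size at most $e^{C\sqrt{NN'}}$. By \eqref{lipH}, this map turns $(N+N')H_{N+N'}$ into $NH_N$ up to an error $C\|\Gamma\|_\op\sqrt{N'}$. Together with superadditivity, this gives
\begin{equation}\label{mod}
|\mathsf s(\mathbf n+\mathbf n')-\mathsf s(\mathbf n)|\le C\sqrt{NN'} .
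\end{equation}

By Fekete's lemma, $\mathsf s(\mathbf n)/N$ converges along the multiples of each count vector, to a limit $S_\beta(\mathbf n/N)$. By \eqref{mod}, $S_\beta$ extends to a continuous function on the simplex, and it is concave by superadditivity. The convergence is uniform. Indeed, for any $\delta>0$, every large $\mathbf n$ is a multiple of one of finitely many vectors plus a remainder of sum at most $\delta N$, and \eqref{mod} applies.

Finally, for $s\in\Oc(\mathbf n)$,
\[
0\le\frac{\mathsf s(\mathbf n)}N+\frac\beta4|Q_{\mathbf n}|^2-\bE\,\mathsf M_N(\theta,s)\le\frac{\log|\D|}\beta .
\]
So $\bE\,\mathsf M_N\ge0$ converges uniformly to the continuous function $\inf_\beta\{S_\beta+\frac\beta4|Q|^2\}$. Lemma \ref{ident} identifies this function with \eqref{parisi}.

(ii) Choose $(\theta_i,s_i,s_i')_{i\le N}$ whose empirical law converges to the law of $(\theta,\Delta,\Delta')$, and combine (i) with \eqref{lipH}.

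(iii) For fixed $\theta$ there are at most $(N+1)^{|\Theta||\D|}$ orbits. On each of them, $\mathsf M_N$ is a $CN^{-1/2}$-Lipschitz function of $\Gamma$. Gaussian concentration gives
\[
\bE e^{t\mathsf Z(\theta)}\le1+(N+1)^{|\Theta||\D|}e^{t\epsilon_N+Ct^2/N},
\]
and we take $t=N^{3/4}$.
\end{proof}

By (ii), the Cauchy--Schwarz inequality and the orthogonality of martingale increments,
\begin{equation}\label{lipE}
|\Ec(\Psi)-\Ec(\Psi')|\le\sqrt2\,\|\Psi-\Psi'\|_2\,(\|\Psi\|_2+\|\Psi'\|_2).
\end{equation}
It will matter that this constant does not depend on the number of dates. In particular $0\le\Ec(\Phi(X))\le\sqrt2B^2$, and $v$ is finite.

\section{Decoupling a decision from the past}\label{secDec}

We fix finite sets $\T$ of pasts, $\Ob$ of observations and $\I$ of instructions, a probability $p$ on $\Ob$, and a map $\varphi:\T\times\Ob\times\I\to\Hc$. We write $B'=1+\max|\varphi|$ and identify the span of the values of $\varphi$ with $\R^D$.

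Given $\tau\in\T^N$, a \emph{response} is a law $\Q$ of $(\eta,\zeta)\in\Ob^N\times\I^N$. We put
\[
\Delta_i=\varphi(\tau_i,\eta_i,\zeta_i),\qquad \mathsf C(\tau,\Q)=\big(\E_\Q[\Delta_i\cdot\Delta_j]\big)_{i,j\le N}.
\]
The response is \emph{$\delta$-diffuse} if $|\mathsf C(\tau,\Q)|\le\delta N$. All estimates in this section hold for all $\tau$ simultaneously, so they may be applied to a $\tau$ that depends on $\Gamma$.

\subsection{Uniform concentration and the upper bound}

\begin{Lemma}\label{conc}
For each $\tau$, let $\Qc_\tau$ be a nonempty set of $\delta$-diffuse responses and let $c(\tau,\cdot)$ be a bounded function on it, neither depending on $\Gamma$. Set $\mathsf F_\tau=\sup_{\Q\in\Qc_\tau}\{\E_\Q H_N(\Delta)-c(\tau,\Q)\}$. Then
\[
\bE\max_{\tau\in\T^N}|\mathsf F_\tau-\bE\mathsf F_\tau|\le\delta\sqrt{\log(2|\T|)} .
\]
\end{Lemma}

\begin{proof}
Since $\E_\Q H_N(\Delta)=2^{-1/2}N^{-3/2}\sum_{i,j}\Gamma_{ij}\mathsf C_{ij}$, the function $\mathsf F_\tau$ is $\delta/\sqrt{2N}$-Lipschitz in $\Gamma$. Apply Gaussian concentration and the maximal inequality for $2|\T|^N$ subgaussian variables.
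\end{proof}

\begin{Proposition}\label{upper}
Let $\mathsf R_N$ be the positive part of the supremum of
\[
\E_\Q\big[H_N(\Delta)-\hP(\Delta|\tau,\eta)\big]
\]
over all $\tau\in\T^N$ and all $\delta$-diffuse responses whose $\eta$-marginal satisfies $\mathrm{Ent}(\Q_\eta|p^{\otimes N})\le\sqrt N$. Then $\limsup_N\bE\,\mathsf R_N\le\delta\sqrt{\log(2|\T|)}$.
\end{Proposition}

\begin{proof}
Discard the $\tau$ that admit no such response, and let $\mathsf F_\tau$ be the supremum at fixed $\tau$. Define $\mathsf Z$ as in Proposition \ref{static}(iii), with $\Theta=\T\times\Ob$ and $\D$ the range of $\varphi$. The entropy inequality gives
\[
\mathsf F_\tau\le\sup_\Q\E_\Q\mathsf Z(\tau,\eta)\le N^{-3/4}\Big(\sqrt N+\log\int e^{N^{3/4}\mathsf Z(\tau,\eta)}\,p^{\otimes N}(\d\eta)\Big).
\]
By Jensen's inequality and Proposition \ref{static}(iii), $\max_\tau\bE\mathsf F_\tau\le o(1)$. Lemma \ref{conc} concludes.
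\end{proof}

\subsection{Reshuffling and the lower bound}

Let $\kappa$ be a kernel from $\T\times\Ob$ to $\I$ such that
\begin{equation}\label{centre}
\sum_{e\in\Ob}\sum_{z\in\I}p(e)\,\kappa(z|\theta,e)\,\varphi(\theta,e,z)=0\qquad\text{for every }\theta\in\T .
\end{equation}
Given $\tau$, draw $\eta$ from $p^{\otimes N}$ and then $\zeta^0_i$ from $\kappa(\cdot|\tau_i,\eta_i)$, independently over $i$. A \emph{reshuffling} is the law of $(\eta,\zeta^0\circ\pi)$, where $\pi$ is a random element of $\mathfrak S(\tau,\eta)$ that may depend on $(\eta,\zeta^0)$.

The permutation does not change the empirical law of $(\tau_i,\eta_i,\zeta_i)_i$. Hence $c(\tau)=\E_\Q\hP(\Delta|\tau,\eta)$ is the same for all reshufflings. For $\pi=\mathrm{id}$ the matrix $\mathsf C$ is diagonal by \eqref{centre}, so $\delta$-diffuse reshufflings exist for large $N$. They form a compact set.

\begin{Proposition}\label{lower}
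Let $\mathsf F_\tau$ be the maximum of $\E_\Q H_N(\Delta)$ over $\delta$-diffuse reshufflings. Then
\[
\limsup_N\,\bE\max_{\tau\in\T^N}\big(c(\tau)-\mathsf F_\tau\big)^+\le\delta\sqrt{\log(2|\T|)} .
\]
\end{Proposition}

\begin{proof}
By Lemma \ref{conc}, it suffices to show that $\bE\mathsf F_\tau\ge c(\tau)-o(1)$ uniformly in $\tau$. Fix $\beta>0$ and $\gamma\in(0,1)$. Let $\Gamma'=\sqrt\gamma\,\Gamma+\sqrt{1-\gamma}\,\tilde\Gamma$, where $\tilde\Gamma$ is an independent copy of $\Gamma$, and let $H_N'$ be the energy with couplings $\Gamma'$. Given $(\eta,\zeta^0,\Gamma')$, sample $\zeta$ from the orbit of $\zeta^0$ under $\mathfrak S(\tau,\eta)$, with weights proportional to $\exp(\beta NH_N'(\Delta))$. Averaging over $\tilde\Gamma$ defines a reshuffling $\Q^\Gamma$.

\emph{Step 1: its energy.} The conditional mean of $\Gamma$ given $\Gamma'$ is $\sqrt\gamma\,\Gamma'$, and the orbit has at most $|\I|^N$ points. By Proposition \ref{static}(i),
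\begin{equation}\label{energy}
\bE\,\E_{\Q^\Gamma}H_N(\Delta)\ge\sqrt\gamma\,\big(c(\tau)-\epsilon_N-\beta^{-1}\log|\I|\big).
\end{equation}

\emph{Step 2: an expansion of its covariance.} Let $c_{ij}(\Gamma')$ be the conditional expectation of $\Delta_i\cdot\Delta_j$ given $\Gamma'$. Let $\Gamma',\Gamma''$ be standard Gaussian matrices with entrywise correlation $\gamma$. Let $\Delta,\Delta'$ be sampled as above from $\Gamma'$ and $\Gamma''$, with independent copies of $(\eta,\zeta^0)$. Then
\[
\omega_N(\gamma):=N^{-2}\,\bE|\mathsf C(\tau,\Q^\Gamma)|^2=N^{-2}\sum_{i,j}\bE\big[c_{ij}(\Gamma')c_{ij}(\Gamma'')\big]=\bE\,\E|R(\Delta,\Delta')|^2 .
\]
Expanding the $c_{ij}$ in Hermite polynomials gives
\begin{equation}\label{hermite}
\omega_N(\gamma)=\sum_{l\ge0}a_l\gamma^l,\qquad a_l\ge0,\qquad\sum_la_l\le B'^4,
\end{equation}
where the $a_l$ depend on $N$, $\tau$ and $\beta$.

\emph{Step 3: small correlation.} Let $\langle\cdot\rangle$ be the product of the two Gibbs measures. For $y\ge0$, set
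\[
\Psi(\gamma,y)=\bE\,\E\log\big\langle\exp\big(yN|R(\Delta,\Delta')|^2\big)\big\rangle .
\]
Up to an additive constant that does not depend on $(\gamma,y)$, this is the expected logarithm of a partition function over pairs $(\zeta,\zeta')$. By \eqref{cov}, the $\gamma$-derivative of the covariance between two pairs is
\[
\tfrac12\beta^2N\big(|R(\Delta^1,\Delta'^2)|^2+|R(\Delta^2,\Delta'^1)|^2\big)\ge0 .
\]
Dropping the off-diagonal term in \eqref{interp}, we obtain $\partial_\gamma\Psi\le\frac{\beta^2}2\partial_y\Psi$.

At $\gamma=0$ the two samples are independent. The law of $\Gamma'$ is invariant under relabelling of the agents. So, after averaging over $\Gamma'$, the vector $\zeta$ is uniform on its orbit, and $(\eta,\zeta)$ has the same law as $(\eta,\zeta^0)$. By \eqref{centre}, $R(\Delta,\Delta')$ is then an average of $N$ independent centered matrices of norm at most $B'^2$. Each of its $D^2$ entries is subgaussian with parameter $B'^4/N$. By Jensen's inequality, $\Psi(0,y_0)\le\log2$ for some $y_0>0$ depending only on $D$ and $B'$.

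Let $\gamma_0=\min(\frac12,y_0/\beta^2)$. The function $\gamma\mapsto\Psi(\gamma,y_0-\beta^2\gamma/2)$ is nonincreasing on $[0,\gamma_0]$. By Jensen's inequality again,
\[
\tfrac12y_0N\,\omega_N(\gamma_0)\le\Psi(\gamma_0,y_0-\beta^2\gamma_0/2)\le\log2 .
\]

\emph{Step 4: conclusion.} By \eqref{hermite}, $\omega_N(\gamma)\le\gamma_0^{-l}\omega_N(\gamma_0)+B'^4\gamma^l$ for every integer $l\ge1$. Hence $\omega_N(\gamma)\to0$ for each $\gamma<1$, uniformly in $\tau$. So $\Q^\Gamma$ is $\delta$-diffuse with probability tending to one. On the exceptional event we use $|H_N(\Delta)|\le B'^2K_N$ and $\bE K_N^2\le C$. Thus $\bE\mathsf F_\tau$ is at least the right-hand side of \eqref{energy} minus $o(1)$. It remains to let $\beta\to\infty$ and $\gamma\to1$.
\end{proof}

\section{Convergence of the value function}\label{secConv}

\subsection{From a plan to a control}

\begin{Proposition}\label{limsup}
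We have $\limsup_N\bE V_N\le v$.
\end{Proposition}

\begin{proof}
The map $x\mapsto\bE V_N(\Gamma,x)$ is symmetric. By \eqref{lipV}, it is therefore Lipschitz for the $\Wc_2$ distance between empirical measures, uniformly in $N$. So we may replace the initial states by i.i.d.\ samples from $\mu_0$. Fix a plan $\pl$ and $\delta>0$, and let $m_k$ be the martingale of \eqref{defE} for $\Psi=\Phi(X)$. In this proof, constants may depend on $\pl$.

\emph{Step 1: the policy.} Each agent $i$ receives a history $h^i$. Her observations are computed from $(X^i_0,W^i)$ and her control from her instructions, as the plan prescribes. We write $m_k^i=m_k(h_k^i)$ and $\Delta_k^i=m^i_k-m^i_{k-1}$.

At date $0$, draw the instructions independently from $\kappa_0$, and apply the permutation in $\mathfrak S(\eta_0)$ that maximizes $H_N(\Delta_0)$. At date $k\ge1$, use Section \ref{secDec} with $\T$ the support of $h_{k-1}$, $p$ the law of $\eta_k$, $\kappa=\kappa_k$ and $\varphi=m_k-m_{k-1}$. Condition \eqref{centre} is the martingale property. With $\tau=(h^i_{k-1})_i$, let $\Q$ be a $\delta$-diffuse reshuffling that attains $\mathsf F_\tau$. The observations at date $k$ are independent of the past and have law $p^{\otimes N}$. The planner draws the instructions from $\Q$ conditionally on them. This control is admissible.

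\emph{Step 2: the mean-field cost.} The permutations preserve the empirical law of the histories. By induction on $k$, and for every $\Gamma$, the empirical law of $(h^i)_i$ is distributed as that of $N$ independent copies of $h$.

Let $\bar X^i$ solve the equation of agent $i$, with $\mu_t^N$ replaced by the flow $\mu_t$ of \eqref{mkv}. The instructions are functions of the observations and of independent randomness. Hence, given all the histories, the pairs $(\bar X^i,\alpha^i)$ are independent, and each has the law of $(X,\alpha)$ given $h=h^i$. Their empirical measure is therefore also distributed as that of an i.i.d.\ sample. Gronwall's lemma gives
\[
\sup_{t\le T}\E\|X_t-\bar X_t\|_N^2\le C\int_0^T\E\,\Wc_2^2\Big(\frac1N\sum_i\delta_{\bar X^i_t},\mu_t\Big)\d t\longrightarrow0,
\]
uniformly in $\Gamma$. Using \eqref{lipH} and the conditional independence, we get
\[
J_N(\alpha)\le J(\pl)-\E H_N\big((m_n^i)_i\big)+K_N\,o(1)+CN^{-3/2}\sum_i|\Gamma_{ii}| .
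\]

\emph{Step 3: the energy.} We expand $H_N(\sum_k\Delta_k)$. At date $k\ge1$, let $\bar\Delta=\E_\Q\Delta_k$ be the conditional mean of $\Delta_k$ given the past. Each of its $D$ coordinates, viewed as a vector $w\in\R^N$, satisfies $ww\trans\le\mathsf C(\tau,\Q)$. Hence $\|\bar\Delta\|_N^2\le D\delta$. The cross term between $(m^i_{k-1})_i$ and $\Delta_k$ thus has expectation at most $CK_N\sqrt\delta$ in absolute value, and
\[
\E H_N\big((m^i_n)_i\big)\ge\sum_{k=0}^n\E H_N(\Delta_k)-CK_N\sqrt\delta .
\]
For $k\ge1$ we have
\[
\E H_N(\Delta_k)=\E\mathsf F_\tau\ge\E c(\tau)-\max_{\tau'}\big(c(\tau')-\mathsf F_{\tau'}\big)^+ .
\]
By Step 2, the law of large numbers and the continuity of $\sP$, the term $\E c(\tau)$ converges to $\sP(m_k-m_{k-1}|h_{k-1},\eta_k)$. Proposition \ref{lower} controls the last term. For $k=0$, Proposition \ref{static}(i) gives $\bE\,\E H_N(\Delta_0)\to\sP(m_0|\eta_0)$. Altogether,
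\[
\limsup_N\bE V_N\le J(\pl)-\Ec(\Phi(X))+C(\delta+\sqrt\delta).
\]
Let $\delta\to0$ and take the infimum over $\pl$.
\end{proof}

\subsection{Time discretization}

Fix $n$ and set $t_k=kT/n$. We choose the following finite data.
\begin{itemize}
\item An observation $\eta_0$, given by a partition of $\R^d$ into $\mu_0$-continuity sets, and points $\bar x(\eta_0)$ with $\E|X_0-\bar x(\eta_0)|^2\le1/n$.
\item Observations $\eta_k$, $k\ge1$, given by one function of $W_{t_k}-W_{t_{k-1}}$, such that $\bar w(\eta_k)=\E[W_{t_k}-W_{t_{k-1}}|\eta_k]$ satisfies $\E|W_{t_k}-W_{t_{k-1}}-\bar w(\eta_k)|^2\le n^{-2}$. Their law is denoted by $p$.
\item An $n^{-1/2}$-net $\A$ of $(\Pc(A),\Wc_1)$. For each $\nu\in\A$ we fix a Borel path $\mathrm a_\nu:[0,T/n)\to A$ whose normalized occupation measure is $\nu$.
\end{itemize}
Consider histories in which each instruction $\zeta_k$ has a component $\nu_k\in\A$. For an arbitrary law $\rho$ on such histories, define functions of $h$ by $\x_0=\bar x(\eta_0)$ and
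\[
\x_{k+1}=\x_k+\frac Tn\int b(\x_k,a,\rho_k)\,\nu_k(\d a)+\sigma(\x_k,\rho_k)\,\bar w(\eta_{k+1}),
\]
where $\rho_k$ is the law of $\x_k$ under $\rho$. Set
\begin{align*}
\mathsf J(\rho)&=\E_\rho\Big[\frac Tn\sum_{k<n}\int f(\x_k,a,\rho_k)\,\nu_k(\d a)+g(\x_n,\rho_n)\Big],\\
F_\rho(h)&=\Big(\sum_{k<n}\phi(\x_k)1_{[t_k,t_{k+1})},\ \psi(\x_n)\Big).
\end{align*}
Both are continuous in $\rho$ and depend only on the components $(\eta_k,\nu_k)_k$. The function $F_\rho$ takes values in the ball of radius $B$ of a finite-dimensional subspace $\Hc_n$ of $\Hc$.

\begin{Lemma}\label{euler}
There is a constant $C$, depending only on $T$ and the coefficients, with the following properties.
\begin{itemize}
\item[(i)] Let $\pl$ be a plan with the above observations and with control $\mathrm a_{\nu_k}(t-t_k)$ on $[t_k,t_{k+1})$. If $\rho$ is the law of its history, then $|J(\pl)-\mathsf J(\rho)|+\|\Phi(X)-F_\rho(h)\|_2\le Cn^{-1/2}$.
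\item[(ii)] Let $\alpha$ be an admissible control and let $\nu^i_k\in\A$ be $\Fc_{t_k}$-measurable. Suppose that either
\begin{itemize}
\item[(a)] $\alpha^i_t=\mathrm a_{\nu^i_k}(t-t_k)$ on each $[t_k,t_{k+1})$, or
\item[(b)] for $k\ge1$, $\nu^i_k$ is a point of $\A$ nearest to the normalized occupation measure of $\alpha^i$ on the previous interval $[t_{k-1},t_k)$.
\end{itemize}
Let $\hat\rho$ be the empirical law of the histories $h^i$. Then, for $N$ larger than some $N_0(n)$,
\[
\big|J_N(\alpha)-\E\big[\mathsf J(\hat\rho)-H_N\big((F_{\hat\rho}(h^i))_i\big)\big]\big|\le CK_Nn^{-1/2}.
\]
\end{itemize}
\end{Lemma}

The proof is given in Appendix \ref{appA}.

\subsection{From a control to a plan}

\begin{Proposition}\label{liminf}
For every $n$, we have $\liminf_N\bE V_N\ge v_n-Cn^{-1/2}$.
\end{Proposition}

\begin{proof}
Fix $\eps\in(0,\frac12)$, an integer $L\ge1$, the matrix $\Gamma$ and an admissible control $\alpha$. We write $o(1)$ for quantities that tend to zero as $N\to\infty$ with $n,\eps,L$ fixed, uniformly in $\Gamma$ and $\alpha$.

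\emph{Step 1: recording the control as a history.} Define $\nu^i_k$ as in Lemma \ref{euler}(ii)(b), with $\nu_0^i$ arbitrary. Let $\M$ be an $\eps$-net of the ball of radius $B$ in $\Hc_n$, contained in this ball, with $\log|\M|\le C_n\log(1/\eps)$. Let $[\,\cdot\,]$ denote rounding to $\M$, and set $Y^i=[F_{\hat\rho}(h^i)]$. This involves only the components $(\eta,\nu)$. By Lemma \ref{euler} and \eqref{lipH},
\begin{equation}\label{s1}
J_N(\alpha)\ge\E\big[\mathsf J(\hat\rho)-H_N(Y)\big]-CK_N(n^{-1/2}+\eps).
\end{equation}

We now reveal a few of the $Y^i$ in advance. For $S\subset\{1,\dots,N\}$, set $\Fc_k'=\Fc_{t_k}\vee\sigma(Y^j,\,j\in S)$ and
\[
M^i_k=\E[Y^i|\Fc_k'],\qquad\Sigma_k=\big(\E[(Y^i-M^i_k)\cdot(Y^j-M^j_k)\,|\,\Fc_k']\big)_{i,j}.
\]
By Lemma \ref{pin}, there is a deterministic $S$ with $|S|\le L$ such that
\begin{equation}\label{sigma}
\E|\Sigma_k|^2\le C_{n,\eps}N^2/L,\qquad 0\le k\le n.
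\end{equation}
Set $z^i_k=[M^i_k]$ and $M_{-1}=z_{-1}=0$, and complete the histories by $\zeta^i_k=(\nu^i_k,z^i_k)$. Then $h^i_k$ is $\Fc'_k$-measurable. From now on $\hat\rho$ is the empirical law of these complete histories, and $\Delta_k=z_k-z_{k-1}$.

\emph{Step 2: bounding the energy.} Since $M_n=Y$ and $H_N$ is quadratic,
\begin{equation}\label{s2}
\E H_N(Y)=\sum_{k=0}^n\E H_N(M_k-M_{k-1})\le\sum_{k=0}^n\E H_N(\Delta_k)+C_nK_N\eps .
\end{equation}
Let $k\ge1$. We use Section \ref{secDec} with $\T$ the set of possible values of $h_{k-1}$, with $\I=\A\times\M$ and with $\varphi=z_k-z_{k-1}$. Note that $\log(2|\T|)\le C_n\log(1/\eps)$. Let $\tau=(h^i_{k-1})_i$, and let $\Q$ be the conditional law of $(\eta^i_k,\zeta^i_k)_i$ given $\Fc'_{k-1}$.

The conditional covariance matrix of $M_k-M_{k-1}$ lies between $0$ and $\Sigma_{k-1}$. Its entries differ from those of $\mathsf C(\tau,\Q)$ by at most $8B\eps$. Hence $|\mathsf C(\tau,\Q)|\le|\Sigma_{k-1}|+8B\eps N$. By \eqref{sigma}, $\Q$ is $\delta$-diffuse for $\delta=(8B+1)\eps$, outside an event of probability at most $C_{n,\eps}/L$.

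Since the observations at date $k$ are independent of $\Fc_{t_{k-1}}$, the quantity $\E\,\mathrm{Ent}(\Q_\eta|p^{\otimes N})$ is their conditional mutual information with $(Y^j)_{j\in S}$ given $\Fc_{t_{k-1}}$. It is at most $L\log|\M|$. So the entropy is at most $\sqrt N$ outside an event of probability $o(1)$. Therefore
\begin{equation}\label{s3}
\E H_N(\Delta_k)\le\E\,\hP(\Delta_k|h_{k-1},\eta_k)+\mathsf R_{k,N}+K_N\big(C_{n,\eps}/L+o(1)\big).
\end{equation}
Here $\mathsf R_{k,N}$ depends on $\Gamma$ but not on $\alpha$, and Proposition \ref{upper} gives
\[
\limsup_N\bE\,\mathsf R_{k,N}\le C_n\eps\sqrt{\log(1/\eps)}.
\]
For $k=0$ the vector $\eta_0$ is deterministic, and \eqref{s3} holds with $\mathsf R_{0,N}=\mathsf Z(\eta_0)$. Its mean tends to zero by Proposition \ref{static}(iii).

\emph{Step 3: the recorded predictions are correct.} Let $\hat m_k=\E_{\hat\rho}[F_{\hat\rho}(h)|h_k]$. Since $z_k$ is a function of $h_k$, summing over the possible values $\theta$ of $h_k$ gives
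\begin{align*}
\E_{\hat\rho}|\hat m_k-z_k|&=\sum_\theta\Big|\frac1N\sum_i1_{\{h^i_k=\theta\}}\big(F_{\hat\rho}(h^i)-z^i_k\big)\Big|\\
&\le2\eps+\sum_\theta\Big|\frac1N\sum_i1_{\{h^i_k=\theta\}}(Y^i-M^i_k)\Big| .
\end{align*}
Each term of the last sum has conditional second moment at most $|\Sigma_k|/N$ given $\Fc_k'$. By \eqref{sigma}, we get $\E\,\E_{\hat\rho}|\hat m_k-z_k|\le2\eps+C_{n,\eps}L^{-1/4}$. All these variables are bounded by $B$, so Proposition \ref{static}(ii) yields
\begin{equation}\label{s4}
\sum_{k=0}^n\E\,\hP(\Delta_k|h_{k-1},\eta_k)\le\E\,\Ec_{\hat\rho}(F_{\hat\rho})+C_n\sqrt\eps+C_{n,\eps}L^{-1/8}.
\end{equation}

\emph{Step 4: the empirical law is almost a plan.} Let $\Xi(\rho)=\mathsf J(\rho)-\Ec_\rho(F_\rho)$. This function is continuous on the compact simplex of laws of histories. Indeed, if $\rho_j\to\rho$, the conditional expectations of $F_{\rho_j}$ converge on the atoms charged by $\rho$, and stay bounded on the others, whose mass vanishes. Proposition \ref{static}(i)--(ii) then applies.

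Let $\Rc$ be the set of laws under which $\eta_0$ has the law induced by $\mu_0$ and
\begin{equation}\label{eqR}
\rho(h_{k-1}=\theta,\ \eta_k=e)=\rho(h_{k-1}=\theta)\,p(e)\qquad\text{for all }k\ge1,\ \theta,\ e .
\end{equation}
Each $\rho\in\Rc$ is the law of the history of a plan as in Lemma \ref{euler}(i): take for $\kappa_k$ the conditional laws of $\zeta_k$ under $\rho$. By that lemma and \eqref{lipE}, we have $\Xi\ge v_n-Cn^{-1/2}$ on $\Rc$.

The law of $\eta_0$ under $\hat\rho$ converges to the required one by Assumption \ref{A1}. Next, $h^i_{k-1}$ is a function of $\Fc_{t_{k-1}}$-measurable data and of $(Y^j)_{j\in S}$, which takes at most $|\M|^L$ values. Freeze this last argument at one value. The difference between the two sides of \eqref{eqR} for $\hat\rho$ is then an average of $N$ conditionally independent centered terms bounded by one. Summing over the frozen values, the true difference has second moment at most $|\M|^L/N$. By compactness and continuity,
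\begin{equation}\label{s5}
\E\,\Xi(\hat\rho)\ge v_n-Cn^{-1/2}-o(1).
\end{equation}

Combine \eqref{s1}, \eqref{s2}, \eqref{s3}, \eqref{s4} and \eqref{s5}. No error term depends on $\alpha$. Taking the infimum over $\alpha$ and then the average over $\Gamma$, we get
\[
\liminf_N\bE V_N\ge v_n-Cn^{-1/2}-C_n\sqrt\eps-C_{n,\eps}L^{-1/8}.
\]
Let $L\to\infty$ and then $\eps\to0$.
\end{proof}

\subsection{General couplings}\label{secUniv}

\begin{proof}[Proof of Theorem \ref{main}]
Since $v_n\ge v$, Propositions \ref{limsup} and \ref{liminf} show that $\bE V_N\to v$ for Gaussian couplings, and that $v_n-v\le Cn^{-1/2}$.

We pass to general couplings by the Lindeberg method, used for the SK model in \cite{CH}. Let
\[
V_N^n=\min_{\nu_0\in\A^N}\E_{\eta_1}\cdots\min_{\nu_{n-1}\in\A^N}\E_{\eta_n}\Big[\mathsf J(\hat\rho)-H_N\big((F_{\hat\rho}(h^i))_i\big)\Big].
\]
By backward induction, this is the infimum of the expectation in Lemma \ref{euler}(ii) over all adapted $(\nu_k^i)$. Cases (a) and (b) of that lemma give $|V_N-V_N^n|\le CK_Nn^{-1/2}$ for large $N$.

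Replace each minimum by $-\frac1{\beta N}\log\sum_{\nu_k}e^{-\beta N(\cdot)}$. This changes $V^n_N$ by at most $n\log|\A|/\beta$. Consider the derivatives with respect to one entry $\Gamma_{ij}$. The bracket above is affine in $\Gamma_{ij}$, with slope at most $\varsigma=B^2N^{-3/2}$. If a family of functions has its first three derivatives bounded by $(\varsigma,d_2,d_3)$, an expectation preserves these bounds, and the smoothed minimum has the bounds
\[
\big(\varsigma,\ \ d_2+\beta N\varsigma^2,\ \ d_3+6\beta N\varsigma d_2+8\beta^2N^2\varsigma^3\big).
\]
So the smoothed value has third derivative at most $C_n\beta^2N^{-5/2}$. Exchanging the $N^2$ entries for Gaussian ones, one at a time, changes its mean by at most
\[
C_n\beta^2N^{-1/2}\Big(1+\max_{i,j}\bE|\Gamma_{ij}|^3\Big)=o(1).
\]
Since $\bE K_N$ is bounded, letting $N$, $\beta$ and $n$ tend to infinity in this order shows that $\bE V_N\to v$ under Assumption \ref{A2}.

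Finally, $V_N$ is $\varsigma$-Lipschitz in each entry. The Efron--Stein inequality bounds its variance by $N^2\varsigma^2=B^4/N$.
\end{proof}

\appendix

\section{Discretization of the state equations}\label{appA}

\begin{proof}[Proof of Lemma \ref{euler}]
We treat case (ii)(b). Write $\x^i_k=\x_k(h^i)$, computed with $\rho=\hat\rho$, and $e_k=\E\|X_{t_k}-\x_k\|_N^2$. The $\x^i_k$ are $\Fc_{t_k}$-measurable. By Assumption \ref{A1} and the choice of the partition, $e_0\le2/n$ for large $N$. The coefficients are bounded, so $\E\|X_t-X_s\|_N^2\le C|t-s|$. Also, the $\Wc_2$ distance between two empirical measures is at most the $\|\cdot\|_N$ distance between the corresponding vectors.

For $1\le l<n$, the choice of $\nu^i_l$ and the Lipschitz continuity of $b$ show that the vector
\[
\Big(\int_{t_{l-1}}^{t_l}b(X^i_t,\alpha^i_t,\mu^N_t)\,\d t-\frac Tn\int b(X^i_{t_l},a,\mu^N_{t_l})\,\nu^i_l(\d a)\Big)_{i\le N}
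\]
has norm at most $Cn^{-3/2}$ for $(\E\|\cdot\|_N^2)^{1/2}$. When we compare the two drifts up to time $t_k$, the shift of one step leaves only two unmatched terms, each of size $O(1/n)$.

The difference between the noise terms up to time $t_k$ is
\[
\sum_{l<k}\int_{t_l}^{t_{l+1}}\big(\sigma(X^i_t,\mu^N_t)-\sigma(\x^i_l,\hat\rho_l)\big)\d W^i_t+\sum_{l<k}\sigma(\x^i_l,\hat\rho_l)\big(W^i_{t_{l+1}}-W^i_{t_l}-\bar w(\eta^i_{l+1})\big).
\]
The first sum is estimated by the It\^o isometry. The second is a sum of martingale differences with total variance $O(1/n)$. Hence
\[
e_k\le\frac Cn+\frac Cn\sum_{l<k}e_l,
\]
and $\max_ke_k\le C/n$ by Gronwall's lemma. The running cost is compared in the same way as the drift. The estimates for $g$, $\phi$ and $\psi$ follow from their Lipschitz continuity, and the estimate for $H_N$ from \eqref{lipH}.

Case (ii)(a) is the same, with no shift. For (i), repeat case (ii)(a) with laws in place of empirical measures, using $\Wc_2(\mu_{t_k},\rho_k)\le\|X_{t_k}-\x_k\|_2$.
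\end{proof}

\section{Some auxiliary results}\label{appB}

We first recall \cite[Theorem 1.1]{Che}. It is stated there with Ruelle cascades and general monotone paths. For step paths, which suffice by continuity, the cascade reduces to the recursion below; see \cite[Chapter 2]{PanB}. The support of $P_1$ can be brought into the unit ball by scaling.

\begin{Theorem}[\cite{Che}]\label{chen}
Let $P_1$ be a compactly supported probability on $\R^{D'}$. Let $\xi$ be a smooth convex function on $\R^{D'\times D'}$ with $\xi(0)=0$ and $\xi(a)=\xi(a\trans)$, such that $\xi$ and $\nabla\xi$ are nondecreasing on positive semidefinite matrices. For each $K$, let $\mathsf H$ be a centered Gaussian process on $(\R^{D'})^K$ with covariance $K\xi(R(s,s'))$. Then
\begin{multline*}
\lim_{K\to\infty}\frac1K\bE\log\int e^{\mathsf H(s)-\frac K2\xi(R(s,s))}P_1^{\otimes K}(\d s)\\
=\inf\Big\{\E\mathsf U_0+\frac12\sum_{l=0}^r(y_{l+1}-y_l)\big(a_l\cdot\nabla\xi(a_l)-\xi(a_l)\big)\Big\}.
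\end{multline*}
The infimum is over $r\ge0$, $0=y_0<\dots<y_{r+1}=1$ and $0\le a_0\le\dots\le a_r$. Here
\[
\mathsf U_r=\log\int e^{s\cdot(w_0+\dots+w_r)-\frac12s\cdot\nabla\xi(a_r)s}P_1(\d s),\qquad\mathsf U_{l-1}=\frac1{y_l}\log\E_{w_l}e^{y_l\mathsf U_l},
\]
and the $w_l$ are independent centered Gaussian vectors such that $w_0+\dots+w_l$ has covariance $\nabla\xi(a_l)$.
\end{Theorem}

\begin{Lemma}\label{ident}
Let $\rho$ be the law of $(\theta,\Delta)$ and let $S_\beta$ be as in the proof of Proposition \ref{static}. Then $S_\beta(\rho)+\frac\beta4|Q|^2$ equals the infimum in \eqref{parisi} taken at fixed $\beta$.
\end{Lemma}

\begin{proof}
We may reduce $\Theta$ and $\D$ to the ranges of $\theta$ and $\Delta$. Let $\varpi$ be the law of $\theta$, and set
\[
\Lambda_\varpi(\lambda)=\max\Big\{S_\beta(\rho')+\int\lambda\,\d\rho'\ :\ \rho'\text{ has first marginal }\varpi\Big\}.
\]
Since $S_\beta$ is concave and continuous, $S_\beta(\rho)=\inf_\lambda\{\Lambda_\varpi(\lambda)-\int\lambda\,\d\rho\}$. There are polynomially many orbits, so by Gaussian concentration
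\[
\Lambda_\varpi(\lambda)=\lim_N\frac1{\beta N}\bE\log\sum_{s\in\D^N}\exp\Big(\beta NH_N(s)-\frac{\beta^2N}4|R(s,s)|^2+\beta\sum_i\lambda(\theta_i,s_i)\Big)
\]
whenever the types $\theta_i$ have proportions $\varpi$.

Suppose first that $\varpi$ is rational, with common denominator $M$. As in \cite{Che2}, group the $N=MK$ sites into $K$ blocks, each with types $\theta_1,\dots,\theta_M$ in proportions $\varpi$. View a block as one spin in $\R^{MD}$. Its reference measure $P_1$ is the product of the measures on $\D$ with weights proportional to $e^{\beta\lambda(\theta_j,\cdot)}$.

By \eqref{cov}, the process $\beta NH_N$ has the covariance required in Theorem \ref{chen}, with $\xi(a)=\frac12\beta^2M|\bar a|^2$, where $\bar a$ is the average of the $M$ diagonal blocks of $a$. This function satisfies the hypotheses, with
\[
\nabla\xi(a)=\beta^2\,\mathrm{diag}(\bar a,\dots,\bar a),\qquad a\cdot\nabla\xi(a)-\xi(a)=\xi(a).
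\]
The recursion therefore factorizes over the $M$ sites of a block. Set $q_l=\bar a_l$ and $\beta_l=\beta y_l$, and divide by $\beta M$. The normalization of $P_1$ cancels from both sides, and a summation by parts gives
\begin{equation}\label{Lam}
\Lambda_\varpi(\lambda)=\inf\Big\{\sum_{\theta}\varpi(\theta)\,\E U_0(\theta)+\frac\beta4|q_r|^2-\frac14\sum_{l=1}^r\beta_l\big(|q_l|^2-|q_{l-1}|^2\big)\Big\}.
\end{equation}
In this formula $U_0$ is computed with $\lambda'(\theta,s)=\lambda(\theta,s)-\frac\beta2s\cdot q_rs$ in place of $\lambda$.

The left-hand side of \eqref{Lam} is continuous in $\varpi$. The right-hand side is concave in $\varpi$ and finite at rational points, hence continuous on the open simplex. So \eqref{Lam} holds for every $\varpi$ with full support.

Finally $\int\lambda\,\d\rho=\int\lambda'\,\d\rho+\frac\beta2q_r\cdot Q$. Taking $\lambda'$ as the variable and adding $\frac\beta4|Q|^2$ completes the square $\frac\beta4|Q-q_r|^2$ in \eqref{parisi}.
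\end{proof}

The last lemma is the pinning argument of \cite{Mon,RT}, applied to several $\sigma$-algebras at once.

\begin{Lemma}\label{pin}
Let $Y^1,\dots,Y^N$ take values in a finite subset $\M$ of the ball of radius $B$ in $\Hc$, let $\mathcal G_0,\dots,\mathcal G_n$ be $\sigma$-algebras, and let $L\ge1$. There is a set $S$ with $|S|\le L$ for which the matrices $\Sigma_k$ of conditional covariances of $(Y^i)_i$ given $\mathcal G_k\vee\sigma(Y^j,\,j\in S)$ satisfy
\[
\sum_{k=0}^n\E|\Sigma_k|^2\le2B^4(n+1)N^2\,\frac{\log|\M|}L .
\]
\end{Lemma}

\begin{proof}
Let $I$ denote conditional mutual information. For all indices $j,i_1,\dots,i_L$, the chain rule gives
\[
\sum_{l=1}^LI\big(Y^{i_l};Y^j\,\big|\,\mathcal G_k,Y^{i_1},\dots,Y^{i_{l-1}}\big)\le\log|\M| .
\]
Sum over $k$ and average over all the indices. There is then a set $S=\{i_1,\dots,i_{l-1}\}$ with
\[
\sum_k\frac1{N^2}\sum_{i,j}I\big(Y^i;Y^j\,\big|\,\mathcal G_k,(Y^{j'})_{j'\in S}\big)\le\frac{(n+1)\log|\M|}L .
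\]
By Pinsker's inequality, $\E(\Sigma_k)_{ij}^2$ is at most $2B^4$ times the corresponding mutual information.
\end{proof}

\end{document}
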